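\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp gradient estimates in simply connected domains]{A nonlinear Brennan theorem and sharp global gradient estimates for quasilinear equations in simply connected planar domains}
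\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global $L^q$ and weighted gradient estimates are proved for equations of $p$-Laplace type in arbitrary bounded simply connected planar domains, for $p\le q<2p$. The upper exponent is sharp. The estimates rest on an analogue of Brennan's conjecture, which we establish for every $1<p<\infty$: a $p$-harmonic function vanishing on the boundary has its gradient in weak $L^{2p}$. The same analysis shows that the dimension of $p$-harmonic measure lies between $1$ and $4/(p+2)$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine, in the plane, the exponents $q\ge p$ for which the estimate
\begin{equation}\label{goal}
\int_\Om|\nabla u|^q\,w\,dx\le C\int_\Om|\bff|^q\,w\,dx
\end{equation}
remains true when no flatness or regularity is required of $\partial\Om$. Here $w$ is a weight, $\Om\subset\RR^2$ is a bounded domain, $1<p<\infty$, and $u\in W^{1,p}_0(\Om)$ is the weak solution of
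\begin{equation}\label{pde}
\left\{\begin{array}{rcll}
\dv\cA(x,\nabla u)&=&\dv|\bff|^{p-2}\bff&\text{in }\Om,\\
u&=&0&\text{on }\partial\Om
\end{array}\right.
\end{equation}
with a datum $\bff\in L^p(\Om,\RR^2)$. The model operator is the $p$-Laplacian, for which $\cA(x,\xi)=|\xi|^{p-2}\xi$.

More precisely, the nonlinearity is assumed to be variational and homogeneous:
\begin{equation}\label{homog}
\cA(x,\xi)=D_\xi F(x,\xi),\qquad F(x,t\xi)=|t|^pF(x,\xi)\quad\text{for }t\in\RR,
\end{equation}
where $F$ is measurable in $x\in\RR^2$ and of class $C^2$ in $\xi\ne0$. We also impose, for a.e.\ $x$ and all $(\xi,\eta)\neq(0,0)$, the usual bounds
\begin{align}
\langle\cA(x,\xi)-\cA(x,\eta),\xi-\eta\rangle&\ge\La_0(|\xi|^2+|\eta|^2)^{\frac{p-2}{2}}|\xi-\eta|^2,\label{monotone}\\
|\cA(x,\xi)-\cA(x,\eta)|&\le\La_1(|\xi|^2+|\eta|^2)^{\frac{p-2}{2}}|\xi-\eta|,\label{lipschitz}
\end{align}
with constants $\La_0,\La_1>0$. The dependence on $x$ is measured as follows.

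\begin{definition}
For a ball $B$ let $\overline{\cA}_B(\xi)=\fint_B\cA(x,\xi)\,dx$ and
\[
\Upsilon(\cA,B)(x)=\sup_{\xi\ne0}\frac{|\cA(x,\xi)-\overline{\cA}_B(\xi)|}{|\xi|^{p-1}}.
\]
We denote by $[\cA]^{R_0}$ the supremum of $\fint_B\Upsilon(\cA,B)\,dx$ over all balls of radius at most $R_0$.
\end{definition}

The only assumption on the domain is that it has no small holes.

\begin{definition}
A bounded open set $\Om\subset\RR^2$ is called $R_0$-simply connected if every connected component of $\RR^2\setminus\Om$ has diameter at least $R_0$.
\end{definition}

A bounded simply connected domain has this property for every $R_0$, and a finitely connected one without punctures has it for some $R_0$. Slits, cusps, spirals and boundaries of positive area are all allowed.

We write $A_s$, $1\le s<\infty$, for the Muckenhoupt classes, $[w]_s$ for the $A_s$ constant of $w$, and $w(E)=\int_Ew\,dx$. A weight belongs to the reverse H\"older class $RH_\sigma$, $\sigma>1$, if
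\[
[w]_{RH_\sigma}:=\sup_B\Big(\fint_Bw^\sigma dx\Big)^{1/\sigma}\Big(\fint_Bw\,dx\Big)^{-1}<\infty .
\]
For $0<q<\infty$ and $0<t\le\infty$, the weighted Lorentz space $L_w(q,t)(\Om)$ is defined by the quasinorm
\[
\|g\|_{L_w(q,t)(\Om)}=\big\|\la\,w(\{x\in\Om:|g(x)|>\la\})^{1/q}\big\|_{L^t((0,\infty),\,d\la/\la)}.
\]
The choice $t=q$ gives $L^q_w(\Om)$.

Our main result reads as follows.

\begin{theorem}\label{main}
Let $\cA$ satisfy \eqref{homog}--\eqref{lipschitz}. Let $p\le q<2p$, $0<t\le\infty$, and
\[
w\in A_{q/p}\cap RH_\sigma,\qquad \sigma=\frac{2p}{2p-q}.
\]
There is $\ga=\ga(p,\La_0,\La_1,q,[w]_{RH_\sigma})>0$ with the following property. If $\Om$ is $R_0$-simply connected and $[\cA]^{R_0}\le\ga$, then the solution of \eqref{pde} satisfies
\[
\|\nabla u\|_{L_w(q,t)(\Om)}\le C\|\bff\|_{L_w(q,t)(\Om)},
\]
where $C=C(p,\La_0,\La_1,q,t,[w]_{q/p},[w]_{RH_\sigma},\diam(\Om)/R_0)$.
\end{theorem}

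For the $p$-Laplacian in a bounded simply connected domain we may take $R_0=\diam(\Om)$. Thus
\begin{equation}\label{unweighted}
\|\nabla u\|_{L^q(\Om)}\le C(p,q)\,\|\bff\|_{L^q(\Om)},\qquad p\le q<2p,
\end{equation}
with a constant that does not depend on the domain. At the natural exponent $q=p$, we get \eqref{goal} for all $w\in A_1\cap RH_2$. Neither $2p$ nor $\sigma$ can be improved, as the next theorem shows. Its proof is given in the Appendix.

\begin{theorem}\label{sharp}
Let $\Om$ be the unit disc slit along a radius, and let $\cA(x,\xi)=|\xi|^{p-2}\xi$. There is a bounded $\bff$ for which the solution of \eqref{pde} has $\nabla u\notin L^{2p}(\Om)$. Moreover, for $p\le q<2p$, inequality \eqref{goal} fails for an $A_1$ weight that lies in $RH_\sigma$ for all $\sigma<2p/(2p-q)$.
\end{theorem}

Estimates of the form \eqref{goal} with $q>p$ go back to Iwaniec \cite{I}. They are known for all $q>p$ in domains that are sufficiently flat in the sense of Reifenberg; see \cite{BWZ}, and \cite{MP} for weights. Adimurthi and Phuc \cite{AP1} reached the end-point $q=p$, $w\in A_1$, in such domains. These results hold in every dimension and do not need \eqref{homog}, but flatness is essential to them. The results that assume only a capacity density condition are restricted to $q$ near $p$; see \cite{KK,AP2}. For Lipschitz domains, the sharp range for the Laplacian was found by Jerison and Kenig \cite{JK}. For $p\ge2$ and more regular data, the fractional differentiability theorem of Savar\'e \cite{Sav} gives $\nabla u\in L^q$, $q<2p$, in planar Lipschitz domains. Inequality \eqref{unweighted} says that the exponent $2p$ is in fact due to topology alone. We do not consider $q<p$, where the estimate can fail even in a disc; see \cite{Sch} and the related construction in \cite{CT}.

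The key to Theorem \ref{main} is the following end-point bound for the homogeneous equation.

\begin{theorem}\label{brennan}
Let $\cA=\cA(\xi)$ satisfy \eqref{homog}--\eqref{lipschitz}, and let $\Om$ be $R_0$-simply connected. Let $B_R$ be any ball with $R<R_0/12$. If $v\in W^{1,p}_0(\Om)$ solves $\dv\cA(\nabla v)=0$ in $\Om\cap B_{6R}$, then
\[
\sup_{\la>0}\ \la\left(\frac{|\{x\in B_R:|\nabla v|>\la\}|}{|B_R|}\right)^{\frac1{2p}}\le C(p,\La_0,\La_1)\fint_{B_{6R}}|\nabla v|\,dx .
\]
\end{theorem}

After multiplication by a cut-off function, this applies to the $p$-harmonic Green function of any bounded simply connected domain. Its gradient is therefore in weak $L^{2p}$ away from the pole. When $p=2$, that gradient is comparable near the boundary to the derivative of a conformal map $\varphi$ onto the disc, and the statement that $\varphi'\in L^q(\Om)$ for all $q<4$ is Brennan's conjecture \cite{Bre}. The conjecture was recently proved in the preprint \cite{OA1}; see also \cite{OA2,BIPS}. The contribution of Theorem \ref{brennan} is the nonlinear case, where conformal maps are not available.

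Our analysis also has a consequence for $p$-harmonic measure. Let $\Om$ be a bounded simply connected domain and $B\Subset\Om$ a ball. Let $u\in W^{1,p}_0(\Om)$ be equal to $1$ on $\overline B$ and $p$-harmonic in $\Om\setminus\overline B$. The $p$-harmonic measure is the positive measure $\mu$ on $\partial\Om$ such that
\begin{equation}\label{mu}
\int\varphi\,d\mu=-\int_\Om|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dx,\qquad\varphi\in C_c^\infty(\RR^2\setminus\overline B).
\end{equation}
Its dimension $\dim\mu$ is the least Hausdorff dimension of a Borel set of full measure. Makarov \cite{Mak} proved that $\dim\mu=1$ if $p=2$. Following work of Bennewitz and Lewis \cite{BL}, it was shown by Lewis, Nystr\"om and Poggi-Corradini \cite{LNP} that $\dim\mu\ge1$ if $p<2$ and $\dim\mu\le1$ if $p>2$. We obtain bounds in the opposite direction.

\begin{theorem}\label{dimension}
Let $\Om$ be a bounded simply connected domain. If $1<p<2$, then $\mu$ is carried by a set of Hausdorff dimension at most $4/(p+2)$. If $p>2$, then $\mu$ vanishes on every Borel set of Hausdorff dimension less than $4/(p+2)$. Consequently, by \cite{LNP},
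\[
1\le\dim\mu\le\frac4{p+2}\quad(1<p<2),\qquad\frac4{p+2}\le\dim\mu\le1\quad(p>2).
\]
\end{theorem}

In particular $\dim\mu<4/3$ for all $p$, and $\dim\mu\to1$ as $p\to2$, uniformly in $\Om$. We do not know whether $4/(p+2)$ is optimal.

One idea in our proofs is taken from \cite{OA1,OA2}. It consists in comparing the numbers of saddles and maxima of $u(x)^k/|x-y|$ above a given level, and in integrating over $y$ by means of the map that sends a critical point $x$ to $y$. In those papers $u$ is the imaginary part of a conformal map onto a half-plane, and the count is combined with a probability law on the compact class of normalized univalent functions. We carry out the count for quasilinear equations by comparison with cones (Lemma \ref{index}). In place of the probability law we use a pointwise divergence identity (Lemma \ref{identity}). Together they give a monotonicity formula for the distribution of the gradient (Theorem \ref{monotonicity}), which is localized by a barrier in Section \ref{sec-local}. The passage from Theorem \ref{brennan} to Theorem \ref{main} follows known lines. It uses the good-$\la$ method of \cite{CP} in the limited range form of \cite{Shen,AM}, run slightly below the natural exponent as in \cite{AP1}.

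\medskip
\noindent{\bf Notation:} We write $a\lesssim b$ if $a\le Cb$ with $C=C(p,\La_0,\La_1)$. Functions in $W^{1,p}_0(\Om)$ and the datum $\bff$ are extended by zero. The uncentered Hardy--Littlewood maximal operator is $\mm$, and $\mm_sg=\mm(|g|^s)^{1/s}$. We use freely the basic theory of sub- and supersolutions in \cite{HKM}. When $\cA=\cA(\xi)$, we also use the interior $C^{1,\alpha}$ estimates of \cite{Tol}, and in particular the bound
\begin{equation}\label{interior}
|\nabla v(x)|\lesssim\frac1r\fint_{B_r(x)}|v|\,dy\qquad\text{if }\dv\cA(\nabla v)=0\text{ in }B_r(x).
\end{equation}

\section{A monotonicity formula}\label{sec-mono}

In this section $\cA=DF$ satisfies \eqref{homog}--\eqref{lipschitz}, does not depend on $x$, and is $C^\infty$ away from the origin. No constant will depend on this extra smoothness.

The function $H=(pF)^{1/p}$ is a norm whose unit circle has positive curvature. We have $\cA=H^{p-1}DH$ and $\La_0|\xi|^p\le H(\xi)^p\le\La_1|\xi|^p$. The dual norm $H_0$ is smooth away from the origin and satisfies
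\[
H_0(DH(\xi))=1,\qquad DH_0(DH(\xi))=\xi/H(\xi).
\]
The same relations hold with $H$ and $H_0$ exchanged. Hence $e:=D\log H$ is a diffeomorphism of $\RR^2\setminus\{0\}$, homogeneous of degree $-1$, and
\begin{equation}\label{dual}
e^{-1}=D\log H_0,\qquad H_0(e(\xi))=1/H(\xi),\qquad\det De<0.
\end{equation}
The last inequality holds because the quadratic form $D^2\log H(\xi)$ is negative on $\xi$ and positive on the tangent to the level curve of $H$. Moreover,
\[
\dv\cA(\nabla H_0)=\dv\big(x/H_0(x)\big)=1/H_0(x)>0,
\]
so the cones $\la H_0(\cdot-y)$, $\la>0$, are subsolutions. For the $p$-Laplacian, $H=H_0=|\cdot|$ and $e(\xi)=\xi/|\xi|^2$.

Let $D$ be a bounded domain with smooth boundary whose complement is the disjoint union of two nonempty closed sets $E_0$ and $E_1$. Let $u\in C(\RR^2)$ solve
\begin{equation}\label{condenser}
\dv\cA(\nabla u)=0\ \text{ in }D,\qquad u=0\ \text{ on }E_0,\qquad u=1\ \text{ on }E_1 .
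\end{equation}
Then $0<u<1$ in $D$, and $u\in C^1(\overline D)$ by \cite{Lie}. By Hopf's lemma $\nabla u\ne0$ on $\partial D$. By Schauder theory $u$ is smooth on $\{x\in\overline D:\nabla u\ne0\}$.

Fix $0<k\le1$. Only $k=1$ is needed before Section \ref{sec-measure}. In $D$ we set $U=u^k$ and $\rho=H(\nabla U)$. Where $\nabla u\neq0$, we also set
\[
\bn=DH(\nabla u)=DH(\nabla U),\qquad G(x)=x-e\Big(\frac{\nabla U}{U}\Big)=x-\frac U\rho\,\bn .
\]
Since $G=x-\frac uk\,e(\nabla u)$, the map $G$ is smooth on the closure of $\{\rho>\la\}$ for each $\la>0$. We call a number $\la_0>0$ \emph{admissible} if
\begin{itemize}
\item[(i)] $\rho\le\la_0$ at all points of $D$ close enough to $E_1$;
\item[(ii)] no component of $E_0$ lies in a set of the form $\{x:H_0(x-y)\le1/\la_0\}$.
\end{itemize}

\subsection{Counting critical points}
The following lemma adapts the index count of \cite{OA1,OA2} to our equation.

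\begin{lemma}\label{index}
If $\la_0$ is admissible, then
\[
\int_{\{\rho>\la\}}\det DG\,dx\le0\qquad\text{for all }\la\ge\la_0 .
\]
\end{lemma}

\begin{proof}
The integral is right-continuous in $\la$, so we may assume that $\la>\la_0$ and $|\{\rho=\la\}|=0$.

We first flatten $U$ near $E_1$. By (i) there is $\ep>0$ such that $\rho\le\la_0$ on $D\cap\{u\ge1-\ep\}$. Take a smooth nonincreasing $\eta\ge 0$ on $[0,1]$ with $\eta=1$ on $[0,1-\ep]$ and $\eta=0$ near $1$. Put
\[
\widetilde U=\theta(u),\qquad\theta(t)=\int_0^tk\tau^{k-1}\eta(\tau)\,d\tau .
\]
As $\theta$ is concave and nondecreasing, $\widetilde U$ is a positive $C^1$ supersolution in $\RR^2\setminus E_0$. We have $\widetilde U\le1$. Also $\widetilde U=U$ on $\{u<1-\ep\}$, and $H(\nabla\widetilde U)\le\la_0$ elsewhere.

By Sard's theorem, almost every $y\in\RR^2$ is a regular value of $G$ that lies outside the null set $\partial E_0\cup G(\{\rho=\la\})$. Fix such a $y$, and consider on $\RR^2\setminus(E_0\cup\{y\})$ the function
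\[
L(x)=\log\widetilde U(x)-\log H_0(x-y),\qquad\nabla L=\frac{\nabla\widetilde U}{\widetilde U}-e^{-1}(x-y).
\]
A point $x$ is critical for $L$ exactly when $\nabla\widetilde U(x)\ne0$ and $x-y=e(\nabla\widetilde U/\widetilde U)$. In that case $L(x)=\log H(\nabla\widetilde U(x))$ by \eqref{dual}. Thus $\log\la$ is a regular value of $L$, and the critical points above this level form the set
\[
\mathcal C_y=\{x\in D:\rho(x)>\la,\ G(x)=y\}.
\]
Near a point of $\mathcal C_y$ we have $\nabla L(x)=e^{-1}(x-G(x))-e^{-1}(x-y)$. At that point, therefore, $D^2L=-D(e^{-1})(x-y)\,DG$. By \eqref{dual}, the critical point is nondegenerate and its index is $-\sgn\det DG$.

Now let
\[
S=\{x\in\RR^2\setminus E_0:\widetilde U(x)\ge\la H_0(x-y)\}.
\]
This set lies in the convex set $\{H_0(\cdot-y)\le1/\la\}$. It is compact because $y\notin\partial E_0$. Its boundary is the regular level set $\{L=\log\la\}$, a finite union of disjoint $C^1$ Jordan curves. Let $J$ be the bounded domain enclosed by one of these curves. If $J$ met $E_0$, it would contain a whole component of $E_0$, which is excluded by (ii). So $\widetilde U$ is a supersolution near $\overline J$, and it agrees on $\partial J$ with the subsolution $\la H_0(\cdot-y)$. The comparison principle gives $J\subset S$. It follows that $S$ is a disjoint union of $m\ge0$ closed Jordan domains.

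On each boundary curve $\nabla L$ is an inward normal, so it has winding number $1$. If $y\notin E_0$, then $y$ is an interior point of $S$, and $m\ge1$. In that case $\nabla L$ has index $1$ at $y$, since $(x-y)\cdot\nabla L\to-1$ as $x\to y$. The set $\mathcal C_y$ is compact and discrete, hence finite. Summing the indices, we find
\[
-\sum_{x\in\mathcal C_y}\sgn\det DG(x)=m-\chi_{\RR^2\setminus E_0}(y)\ge0 .
\]
The lemma follows on integrating in $y$ and using the area formula.
\end{proof}

\subsection{A divergence identity}
The Jacobian of $G$ is quadratic in the second derivatives of $u$. We show next that the equation removes all second derivatives from it, up to a divergence. Put
\[
\kappa=(p-1)\Big(\frac1k-1\Big),\qquad Z=\bn\dv\bn-(\bn\cdot\nabla)\bn .
\]

\begin{lemma}\label{identity}
Let $\phi$ be a locally bounded Borel function on $(0,\infty)$. Let $\Psi$ and $g$ be locally Lipschitz functions on $(0,\infty)$ such that
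\begin{equation}\label{odes}
t^3\Psi'(t)=\phi(t),\qquad t^{p-1}g'(t)=2(p-1)\Psi(t)-t^{-2}\phi(t)
\end{equation}
for a.e.\ $t$. Then, a.e.\ in $D\cap\{\nabla u\neq0\}$,
\begin{equation}\label{key}
\phi(\rho)\det DG=(1-\kappa)\rho^pg(\rho)-2\kappa\rho^2\Psi(\rho)-\dv V,
\end{equation}
where $V=U^2\Psi(\rho)Z+Ug(\rho)\rho^{p-1}\bn$.
\end{lemma}

\begin{proof}
Every smooth planar vector field $X$ satisfies
\begin{equation}\label{null}
\dv\big(X\dv X-(X\cdot\nabla)X\big)=2\det DX .
\end{equation}
Since $\bn$ takes its values in the curve $\{H_0=1\}$, we have $\det D\bn=0$. The homogeneity of $H$ gives $DH(\xi)\cdot\xi=H(\xi)$ and $D^2H(\xi)\xi=0$. Hence
\begin{equation}\label{nZ}
\dv Z=0,\qquad\bn\cdot\nabla U=\rho,\qquad Z\cdot\nabla U=\rho\dv\bn .
\end{equation}
Let $\ell=U/\rho$ and $X=\ell\bn$. Then $X\dv X-(X\cdot\nabla)X=\ell^2Z$, so \eqref{null} gives $\det DX=\ell Z\cdot\nabla\ell$. Using $G=x-X$ and \eqref{nZ}, we obtain
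\begin{equation}\label{jac}
\begin{aligned}
\det DG&=1-\bn\cdot\nabla\ell-\ell\dv\bn+\ell Z\cdot\nabla\ell\\
&=U\rho^{-2}\,\bn\cdot\nabla\rho-U^2\rho^{-3}Z\cdot\nabla\rho .
\end{aligned}
\end{equation}

In terms of $U$, equation \eqref{condenser} reads $\dv(U^\kappa\rho^{p-1}\bn)=0$. Equivalently,
\[
U\rho\dv\bn=-\kappa\rho^2-(p-1)U\,\bn\cdot\nabla\rho .
\]
With $\phi$, $\Psi$, $g$ evaluated at $\rho$, it follows from \eqref{odes} and \eqref{nZ} that
\begin{align*}
\dv(U^2\Psi Z)&=-2\kappa\rho^2\Psi-2(p-1)\Psi\,U\,\bn\cdot\nabla\rho+\phi\,U^2\rho^{-3}Z\cdot\nabla\rho,\\
\dv(Ug\rho^{p-1}\bn)&=(1-\kappa)\rho^pg+\big(2(p-1)\Psi-\rho^{-2}\phi\big)U\,\bn\cdot\nabla\rho .
\end{align*}
Adding these two lines and using \eqref{jac} gives \eqref{key}.
\end{proof}

\subsection{The end-point bound for capacitary functions}
We now take $k=1$, so that $\rho=H(\nabla u)$. Define
\[
\cE(t)=\int_{\{\rho>t\}}\rho^p\,dx,\qquad\Phi(\la)=\int_\la^\infty\Big(\frac1{\la^2}-\frac1{t^2}\Big)t^{1-p}\,\cE(t)\,dt .
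\]
Both are finite, because $\rho$ is bounded.

\begin{theorem}\label{monotonicity}
If $\la_0$ is admissible, then $\la^{2p}\Phi(\la)$ is nonincreasing on $[\la_0,\infty)$.
\end{theorem}

\begin{proof}
Fix $\la\ge\la_0$ and take $\phi=\chi_{(\la,\infty)}$. Let $\Psi$ and $g$ be the solutions of \eqref{odes} that vanish on $(0,\la]$. For $t>\la$,
\[
2\Psi(t)=\la^{-2}-t^{-2},\qquad g'(t)=t^{1-p}\big((p-1)\la^{-2}-pt^{-2}\big).
\]
The field $V$, taken to be zero where $\rho\le\la$, is Lipschitz on $\overline D$. It vanishes on $\partial E_0$, where $u=0$, and near $E_1$ by (i). As $\kappa=0$, Fubini's theorem and Lemmas \ref{identity} and \ref{index} give
\[
\int_\la^\infty g'(t)\cE(t)\,dt=\int_D\rho^pg(\rho)\,dx=\int_{\{\rho>\la\}}\det DG\,dx\le0 .
\]
On the other hand, $\la\Phi'(\la)=-2\la^{-2}\int_\la^\infty t^{1-p}\cE(t)\,dt$. Therefore
\[
\la\Phi'(\la)+2p\,\Phi(\la)=2\int_\la^\infty g'(t)\cE(t)\,dt\le0 .\qedhere
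\]
\end{proof}

\begin{corollary}\label{capacitary}
Let $E_0\subset B_{7/2}(0)$ be a nonempty compact set with smooth boundary, all of whose components have diameter at least $1$. Let $u=0$ on $E_0$, let $u=1$ outside $B_5(0)$, and let $\dv\cA(\nabla u)=0$ in $B_5(0)\setminus E_0$. Then
\[
|\{|\nabla u|>\la\}|\lesssim\la^{-2p}\qquad\text{for all }\la>0 .
\]
\end{corollary}

\begin{proof}
We may add to $E_0$ the bounded components of its complement, since $u=0$ on them. Then $D=B_5\setminus E_0$ is connected. For each unit vector $\nu$, comparison in $B_5\cap\{x\cdot\nu>4\}$ gives $u\ge x\cdot\nu-4$. Hence $0\le1-u\le5-|x|$ in $B_5$. By \eqref{interior} applied to $1-u$, we get $|\nabla u|\lesssim1$ in $B_5\setminus B_4$. So there is an admissible $\la_0=\la_0(p,\La_0,\La_1)$. Also $\cE(0)\lesssim1$, because $u$ has no more energy than $\min\{1,(|x|-4)_+\}$.

Since $\cE$ is nonincreasing, $\la^{-p}\cE(2\la)\lesssim\Phi(\la)$. Theorem \ref{monotonicity} then yields
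\begin{equation}\label{decay}
\cE(t)\lesssim\Phi(\la_0)\,t^{-p}\qquad\text{for }t\ge2\la_0 .
\end{equation}
Inserting this in the definition of $\Phi$, we find for any $T\ge2\la_0$ that
\[
\Phi(\la_0)\lesssim\cE(0)\int_{\la_0}^Tt^{1-p}\,dt+\Phi(\la_0)\int_T^\infty t^{1-2p}\,dt .
\]
As $p>1$, the last term can be absorbed for a suitable $T=T(p,\La_0,\La_1)$. Thus $\Phi(\la_0)\lesssim1$, and \eqref{decay} gives $|\{\rho>t\}|\le t^{-p}\cE(t)\lesssim t^{-2p}$ for $t\ge2\la_0$. For smaller $t$ the bound is trivial.
\end{proof}

\section{Local estimates}\label{sec-local}

Here we prove Theorem \ref{brennan} and then transfer it to solutions of \eqref{pde}. We begin with two elementary inequalities.

\begin{lemma}\label{poincare}
{\rm(a)} Let $B_r(y)\subset B_R$, where the balls need not be concentric. Let $K$ be a connected set that contains $y$ and is not contained in $B_r(y)$. If $z$ is a limit in $W^{1,1}(B_R)$ of Lipschitz functions vanishing on $K$, then
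\[
\fint_{B_R}|z|\,dx\le C\,R\fint_{B_R}|\nabla z|\,dx,\qquad C=C(R/r).
\]

{\rm(b)} Let $O$ be an $R_0$-simply connected open set with $\diam(O)\le NR_0$, $N\ge1$. If $z\in W^{1,p}_0(O)$, then
\[
|z(x)|\le C(N)\dist(x,\partial O)\,\mm(\nabla z)(x)\qquad\text{for a.e. }x\in O .
\]
\end{lemma}

\begin{proof}
(a) We may assume that $z$ is Lipschitz. It has a zero on each circle $\partial B_t(y)$, $t<r$. So $\int_{\partial B_t(y)}|z|\le2\pi t\int_{\partial B_t(y)}|\nabla z|$. Integrate in $t$, and then use the ordinary Poincar\'e inequality in $B_R$.

(b) Let $d=\dist(x,\partial O)=|x-y|$ with $y\in\partial O$. At a Lebesgue point, $z(x)$ differs from its mean over $B_{2d}(x)$ by at most $Cd\,\mm(\nabla z)(x)$. That mean is bounded by (a), with $r=d/(3N)$ and with $K$ the component of $\RR^2\setminus O$ containing $y$.
\end{proof}

\subsection{Boundary estimates}

\begin{proof}[Proof of Theorem \ref{brennan}]
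We may assume that $R=1$ and that the ball is centered at the origin. If $B_{3/2}\subset\Om$, we apply \eqref{interior} to $v$ minus its mean and are done. Suppose then that $B_{3/2}\not\subset\Om$. The functions $v_\pm$ are subsolutions in $B_6$. By local boundedness and Lemma \ref{poincare}(a),
\begin{equation}\label{sup}
M:=\sup_{B_5}|v|\lesssim\fint_{B_6}|v|\,dx\lesssim\fint_{B_6}|\nabla v|\,dx .
\end{equation}

Let $K$ be the union of those components of $\overline{B_3}\setminus\Om$ that meet $\overline{B_2}$. No component of $\RR^2\setminus\Om$ lies in $\overline{B_3}$, since $R_0>12$. By the boundary bumping theorem for continua, each of the components forming $K$ reaches $\partial B_3$. In particular, each has diameter at least $1$.

For $j\ge2$ choose a compact set $K_j$ with smooth boundary such that
\[
K\subset K_j\subset\{\dist(\cdot,K)<1/j\}
\]
and every component of $K_j$ meets $K$. Let $F_j$ be obtained by mollifying $F$ in the angular variable. Then $\cA_j=DF_j$ is smooth away from the origin, satisfies \eqref{homog}--\eqref{lipschitz} with the same constants, and tends to $\cA$ locally uniformly. Let $u_j$ be the function of Corollary \ref{capacitary} for $\cA_j$ and $E_0=K_j$.

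Along a subsequence, $u_j$ converges to a function $u$, weakly in $W^{1,p}(B_5)$ and in $C^1_{\rm loc}(B_5\setminus\overline K)$. We have $0\le u\le1$ and $1-u\in W^{1,p}_0(B_5)$. Moreover, $\dv\cA(\nabla u)=0$ in $B_5\setminus\overline K$, which contains $\Om\cap B_5$. The weak $L^{2p}$ bound of Corollary \ref{capacitary} is equivalent to
\[
\int_E|\nabla u_j|\,dx\lesssim|E|^{1-\frac1{2p}}\qquad\text{for all measurable }E,
\]
so it passes to the limit $u$. By Mazur's lemma, $u$ is a strong limit of Lipschitz functions vanishing on $K$.

The functions $(\pm v-Mu)_+$ are bounded by $\min\{|v|,M(1-u)\}$ in $B_5$. Hence they belong to $W^{1,p}_0(\Om\cap B_5)$. By \eqref{homog}, both $\pm v$ and $Mu$ are solutions in $\Om\cap B_5$. The comparison principle gives
\[
|v|\le Mu\qquad\text{in }B_5 .
\]

Let $x\in\Om\cap B_1$ and $d=\dist(x,\partial\Om)$. If $d\ge1/2$, then $|\nabla v(x)|\lesssim M$ by \eqref{interior}. Otherwise, a point $y\in\partial\Om$ nearest to $x$ belongs to $K$. Then \eqref{interior} and Lemma \ref{poincare}(a) give
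\[
|\nabla v(x)|\lesssim\frac Md\fint_{B_{2d}(y)}u\lesssim M\fint_{B_{2d}(y)}|\nabla u|\le M\,\mm(\chi_{B_5}\nabla u)(x).
\]
Since $\mm$ is bounded on weak $L^{2p}$, the theorem follows from \eqref{sup}.
\end{proof}

\subsection{Difference estimates}
To include the case $q=p$ in Theorem \ref{main}, we need a comparison estimate below the natural exponent. The next lemma is a variant of \cite[Lemma 3.10]{AP2} and is based on the Lipschitz truncation method of Lewis \cite{Lew}. We give the proof, since \cite{AP2} assumes that $p$ does not exceed the dimension.

\begin{lemma}\label{comparison}
Let $\cA$ satisfy \eqref{homog}--\eqref{lipschitz}, let $O$ be as in Lemma \ref{poincare}{\rm(b)}, and let $\ep\in(0,1)$. There are $0<\overline\de\le\frac12\min\{1,p-1\}$ and $C_\ep$, depending only on $p,\La_0,\La_1,N,\ep$, with the following property. Suppose that $u,v\in W^{1,p}(O)$, $u-v\in W^{1,p}_0(O)$, and
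\[
\dv\cA(x,\nabla u)=\dv\bg,\qquad\dv\cA(x,\nabla v)=0\qquad\text{in }O,
\]
where $|\bg|\le h^{p-1}$ and $0\le h\in L^p(O)$. Then, for $s=p-\de$ with $0<\de\le\overline\de$,
\[
\|\nabla u-\nabla v\|_{L^s(O)}\le\ep\|\nabla u\|_{L^s(O)}+C_\ep\|h\|_{L^s(O)} .
\]
\end{lemma}

\begin{proof}
Let $z=u-v$; we may assume $z\not\equiv0$. Put $m=\mm(\nabla z)$ and
\[
b=|\nabla u|+|\nabla z|+h,\qquad I=\langle\cA(x,\nabla u)-\cA(x,\nabla v),\nabla z\rangle\ge0 .
\]
All integrals and norms below are taken over subsets of $O$. Off a null set, we have $|z(x)-z(x')|\le C|x-x'|(m(x)+m(x'))$. Together with Lemma \ref{poincare}(b), this shows that for each $\la>0$ there is a $C\la$-Lipschitz function that vanishes outside $O$ and equals $z$ a.e.\ on $\{m\le\la\}$. Testing both equations with it gives
\[
\int_{\{m\le\la\}}I\,dx\le\int_{\{m\le\la\}}h^{p-1}m\,dx+C\la\int_{\{m>\la\}}b^{p-1}dx .
\]
Multiply by $\de\la^{-1-\de}$ and integrate over $\la>0$. Since $\|m\|_s\le C\|b\|_s$, H\"older's inequality yields
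\[
\int Im^{-\de}dx\le\int(h^{p-1}+C\de\,b^{p-1})m^{1-\de}dx\le C\big(\|h\|_s^{p-1}+\de\|b\|_s^{p-1}\big)\|b\|_s^{1-\de}.
\]
Let $\eta\in(0,1)$. At points where $|\nabla z|\ge\eta(m+|\nabla u|)$, condition \eqref{monotone} gives $|\nabla z|^s\le C_\eta Im^{-\de}$. Hence
\[
\|\nabla z\|_s^s\le(C\eta+C_\eta\de)\|b\|_s^s+C_\eta\|h\|_s^{p-1}\|b\|_s^{1-\de}.
\]
Choose $\eta$ small, and then $\overline\de$ and $\eta'$ small. If $\|h\|_s\le\eta'\|b\|_s$, we obtain $\|\nabla z\|_s\le\frac\ep2\|b\|_s$, and the claim follows by absorption. Otherwise $\|\nabla z\|_s\le\|b\|_s\le\|h\|_s/\eta'$.
\end{proof}

\begin{corollary}\label{approx}
Let $\cA$ satisfy \eqref{homog}--\eqref{lipschitz} and let $\ep>0$. There are $\ga,\overline\de>0$, depending only on $p,\La_0,\La_1,\ep$, such that the following holds for $s=p-\de$, $0<\de\le\overline\de$. Let $\Om$ be $R_0$-simply connected, $[\cA]^{R_0}\le\ga$, and $R<R_0/24$. If $u$ solves \eqref{pde} and
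\[
\fint_{B_{12R}}|\nabla u|^sdx\le1,\qquad\fint_{B_{12R}}|\bff|^sdx\le\ga^s,
\]
then there is $v\in W^{1,p}_0(\Om)$ such that, for all $\la>0$,
\[
\fint_{B_R}|\nabla u-\nabla v|^sdx\le\ep^s,\qquad|\{x\in B_R:|\nabla v|>\la\}|\lesssim\la^{-2p}|B_R| .
\]
\end{corollary}

\begin{proof}
The sets $O_1=\Om\cap B_{12R}$ and $O_2=\Om\cap B_{6R}$ have connected complements, so Lemma \ref{comparison} applies to them with $N=1$. Write $\overline\cA=\overline\cA_{B_{6R}}$ and $\Upsilon=\Upsilon(\cA,B_{6R})$. Note that $\overline\cA$ satisfies \eqref{homog}--\eqref{lipschitz}. Define $W\in u+W^{1,p}_0(O_1)$ and $v\in W+W^{1,p}_0(O_2)$ by
\[
\dv\cA(x,\nabla W)=0\ \text{ in }O_1,\qquad\dv\overline\cA(\nabla v)=0\ \text{ in }O_2 .
\]
Both functions belong to $W^{1,p}_0(\Om)$. Let $\eta\in(0,1)$. By Lemma \ref{comparison},
\begin{equation}\label{uW}
\Big(\fint_{B_{12R}}|\nabla u-\nabla W|^sdx\Big)^{1/s}\le\eta+C_\eta\ga\le2\eta,
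\end{equation}
provided $\overline\de$ and $\ga$ are small in terms of $\eta$.

Let $p_*=\max\{1,2p/(p+2)\}<p$. Whenever $B_{4r}(x)\subset B_{12R}$, the Caccioppoli and Sobolev--Poincar\'e inequalities give
\[
\Big(\fint_{B_r(x)}|\nabla W|^p\Big)^{1/p}\lesssim\Big(\fint_{B_{4r}(x)}|\nabla W|^{p_*}\Big)^{1/p_*}.
\]
Here one subtracts the mean of $W$ if $B_{2r}(x)\subset\Om$, and uses Lemma \ref{poincare}(a) otherwise. We apply Gehring's lemma and lower the exponent on the right in the usual way (see \cite[Chapter 6]{Giu}). This gives $p_1=p_1(p,\La_0,\La_1)>p$ such that
\begin{equation}\label{gehring}
\Big(\fint_{B_{6R}}|\nabla W|^{p_1}dx\Big)^{1/p_1}\lesssim\fint_{B_{12R}}|\nabla W|\,dx\lesssim1 .
\end{equation}

In $O_2$ we have $\dv\overline\cA(\nabla W)=\dv\bg$ with $\bg=\overline\cA(\nabla W)-\cA(x,\nabla W)$. Thus $|\bg|\le h^{p-1}$ for $h=\Upsilon^{1/(p-1)}|\nabla W|$. Since $\Upsilon\le2\La_1$ and its mean is at most $\ga$, H\"older's inequality and \eqref{gehring} give $(\fint_{B_{6R}}h^p)^{1/p}\lesssim\ga^a$ for some $a=a(p,p_1)>0$. A second application of Lemma \ref{comparison} yields
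\[
\Big(\fint_{B_{6R}}|\nabla W-\nabla v|^sdx\Big)^{1/s}\lesssim\eta+C_\eta\ga^a\le 2\eta
\]
for small $\ga$. Together with \eqref{uW}, this gives the first claim if $\eta$ is small. It also gives $\fint_{B_{6R}}|\nabla v|\lesssim1$, so the second claim follows from Theorem \ref{brennan}.
\end{proof}

\section{Weighted estimates}

Corollary \ref{approx} leads to the following density estimate.

\begin{proposition}\label{density}
Let $\cA$ satisfy \eqref{homog}--\eqref{lipschitz} and let $A>9$. There are $\ga,\overline\de>0$, depending only on $p,\La_0,\La_1,A$, such that the following holds for $s=p-\de$, $0<\de\le\overline\de$. Let $\Om$ be $R_0$-simply connected, let $[\cA]^{R_0}\le\ga$, and let $u$ solve \eqref{pde}. Suppose that $\la>0$ and that a ball $B$ of radius at most $R_0/100$ meets both $\{\mm_s(\nabla u)\le\la\}$ and $\{\mm_s\bff\le\ga\la\}$. Then
\[
|\{x\in B:\mm_s(\nabla u)>A\la\}|\lesssim A^{-2p}|B| .
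\]
\end{proposition}

\begin{proof}
By homogeneity we may take $\la=1$. Apply Corollary \ref{approx} with $B_R=3B$ and $\ep=A^{-2p}$. If a ball $B'$ meets $B$ and is not contained in $3B$, then $B\subset3B'$, and so $\fint_{B'}|\nabla u|^s\le9$. Hence the set in question is contained in
\[
\{\mm_s(\chi_{3B}(\nabla u-\nabla v))>A/2\}\cup\{\mm_p(\chi_{3B}\nabla v)>A/2\}.
\]
By the weak $(1,1)$ inequality, the first set has measure $\lesssim\ep^s|B|\le A^{-2p}|B|$. The second has measure $\lesssim A^{-2p}|B|$, because $\mm$ is bounded on weak $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $R_0\le\diam(\Om)$ and $u\not\equiv0$. By Gehring's lemma, $w$ satisfies a reverse H\"older inequality with an exponent larger than $\sigma$. Since $1-1/\sigma=q/(2p)$, there are $q_1>q$ and $C_w$, depending only on $p$, $q$ and $[w]_{RH_\sigma}$, such that
\begin{equation}\label{RH}
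w(E)\le C_w\big(|E|/|Q|\big)^{\frac{q_1}{2p}}\,w(Q)
\end{equation}
for all squares $Q$ and all measurable $E\subset Q$.

Let $A>9$, to be fixed below, and take $\ga$ and $\overline\de$ from Proposition \ref{density}. Fix $\de\le\overline\de$ so small that Lemma \ref{comparison} also applies with $O=\Om$, $v=0$ and $\ep=1/2$. With $s=p-\de$, it gives
\begin{equation}\label{global}
\|\nabla u\|_{L^s(\Om)}\le C\|\bff\|_{L^s(\Om)}.
\end{equation}

Let $O_\la=\{\mm_s(\nabla u)>\la\}$ and $\la_1=C_1R_0^{-2/s}\|\nabla u\|_{L^s(\Om)}$, where $C_1$ is a large absolute constant. Let $B_0$ be a ball of radius $2\diam(\Om)$ centered in $\Om$. For $\la\ge\la_1$, the weak $(1,1)$ inequality shows that $|O_\la|$ is a small multiple of $R_0^2$. Since $O_\la$ is a union of balls meeting $\Om$, it lies in $B_0$. Moreover, each Whitney square $Q$ of $O_\la$ lies in a ball of comparable size that has radius at most $R_0/100$ and meets the complement of $O_\la$.

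Apply Proposition \ref{density} and \eqref{RH} to those $Q$ that meet $\{\mm_s\bff\le\ga\la\}$, and sum over all $Q$. We get
\[
w(O_{A\la})\le C_2A^{-q_1}w(O_\la)+w(\{\mm_s\bff>\ga\la\}),\qquad\la\ge\la_1,
\]
with $C_2=C_2(p,\La_0,\La_1,q,[w]_{RH_\sigma})$. Now fix $A$ so that $C_2A^{q-q_1}\le2^{-q}$. The function $m(\la)=\la\,w(O_\la)^{1/q}$ then satisfies, for $\la\ge\la_1$,
\[
m(A\la)\le\tfrac12m(\la)+A\la\,w(\{\mm_s\bff>\ga\la\})^{1/q},\qquad m(\la)\le\la\,w(B_0)^{1/q}.
\]
Take the $L^t(d\la/\la)$ norm over $(\la_1,T)$, or its $t$-th power if $t<1$. Absorb the first term on the right and let $T\to\infty$. Estimating the levels $\la<A\la_1$ trivially, we arrive at
\[
\|\nabla u\|_{L_w(q,t)(\Om)}\le C\big(\|\mm_s\bff\|_{L_w(q,t)(\RR^2)}+\la_1w(B_0)^{1/q}\big).
\]
By \eqref{global}, $\la_1\le C\inf_{B_0}\mm_s\bff$. So the second term is controlled by the first. Finally, $q/s>1$ and $w\in A_{q/p}\subset A_{q/s}$. By Muckenhoupt's theorem and interpolation, $\mm_s$ is bounded on $L_w(q,t)(\RR^2)$. This completes the proof.
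\end{proof}

\section{Estimates for $p$-harmonic measure}\label{sec-measure}

In this section $\cA(\xi)=|\xi|^{p-2}\xi$ with $p\ne2$, and $\Om$, $B$, $u$, $\mu$ are as in \eqref{mu}. The function $u$ is continuous on $\RR^2$ and is a subsolution outside $\overline B$. In $\Om$ we write
\[
d=\dist(\cdot,\partial\Om),\qquad P=|\nabla u|+u/d .
\]
Theorem \ref{dimension} will be deduced from the next proposition, which uses Section \ref{sec-mono} with $k<1$.

\begin{proposition}\label{moments}
Let $1<q<2p$, and suppose that either $q=p$ or $(q-p)(q-2)>0$. Then
\[
\int_\Om u^{\beta-1}P^q\,dx<\infty\qquad\text{whenever}\quad\beta>\beta(q):=\frac{(q-p)(q-2)}{2p+(p-2)q}.
\]
\end{proposition}

\begin{proof}
We have $0\le\beta(q)<1$, and we may assume that $\beta<1$. Put $k=1+(\beta-1)/q\in(0,1)$. It is enough to show that $\nabla u^k\in L^q(\Om)$. Indeed, Lemma \ref{poincare}(b) applied to $(u^k-\ep)_+$, with $\ep\to0$, then gives $u^k/d\in L^q(\Om)$.

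Let first $q=p$. For Lipschitz $\psi$ with $\psi(0)=0$, testing the equation with $\psi(u)-\psi(1)u$ gives $\int\psi'(u)|\nabla u|^p=\psi(1)\int|\nabla u|^p$. The claim follows by taking $\psi(t)=(t+\ep)^\beta-\ep^\beta$ and letting $\ep\to0$.

Now let $(q-p)(q-2)>0$. Exhaust $\Om$ by smooth Jordan domains $\Om_j\Supset B$. The corresponding functions $u_j$ converge to $u$ in $C^1_{\rm loc}(\Om\setminus\overline B)$. By Fatou's lemma, it suffices to bound $\|\nabla u_j^k\|_{L^q}$ independently of $j$.

We use the notation of Section \ref{sec-mono} for $u_j$, with $D=\Om_j\setminus\overline B$, $E_0=\RR^2\setminus\Om_j$ and $E_1=\overline B$. Comparison with a radial solution and \eqref{interior} show that $u_j\ge1/2$ and $|\nabla u_j|\le C$ in a fixed neighborhood of $\partial B$. Condition (ii) holds trivially. So there is an admissible $\la_0$ independent of $j$. The critical points of a nonconstant planar $p$-harmonic function are isolated and have negative index, because its complex gradient is quasiregular \cite{Man}. The total index of $\nabla u_j$ in the ring $D$ is zero. Hence $\nabla u_j\ne0$ in $\overline D$, and $\bn$, $Z$, $G$ are smooth on $\overline D$. Also $\rho^q\in L^1(D)$, since $\beta>0$.

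Let $\phi(t)=(t^q-\la_0^q)_+$. Integrating Lemma \ref{index} against $q\la^{q-1}d\la$ over $(\la_0,\infty)$ gives
\begin{equation}\label{phi}
\int_D\phi(\rho)\det DG\,dx\le0 .
\end{equation}
Let $\Psi$ and $g$ solve \eqref{odes}. If $q>\max\{p,2\}$, we require them to vanish on $(0,\la_0]$. If $q<\min\{p,2\}$, we require them to vanish at infinity. In both cases $\Psi(t)$ and $t^{p-1}g(t)$ are bounded on bounded intervals, and as $t\to\infty$,
\[
\Psi(t)\sim\frac{t^{q-2}}{q-2},\qquad g(t)\sim\frac{(2p-q)\,t^{q-p}}{(q-2)(q-p)}.
\]
Thus $Q(t)=(1-\kappa)t^pg(t)-2\kappa t^2\Psi(t)$ satisfies
\[
\lim_{t\to\infty}\frac{Q(t)}{t^q}=\frac{2p-(1+\kappa)q}{(q-2)(q-p)}.
\]
Here $\kappa=(p-1)(1-\beta)/(q+\beta-1)$, and the inequality $(1+\kappa)q<2p$ is equivalent to $\beta>\beta(q)$. So the limit is positive, and $Q(t)\ge ct^q-C$ for all $t>0$, with $c>0$ and $C$ independent of $j$.

We integrate \eqref{key} over $D\cap\{u_j>\ep\}$. On the curve $\{u_j=\ep\}$, for small $\ep$,
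\[
|V|\le C_j\,(U^2\rho^{q-2}+U\rho^{q-1})\le C_j\,\ep^\beta,
\]
so the flux of $V$ through this curve tends to zero with $\ep$. On $\partial B$ the outer normal to $D$ is $\bn$. There \eqref{nZ} gives $V\cdot\bn=\Psi(\rho)\dv\bn+\rho^{p-1}g(\rho)$. This is bounded independently of $j$, since $\rho\le\la_0$ and $|\dv\bn|$ is the curvature of $\partial B$. By \eqref{phi} we conclude that $\int_DQ(\rho)\,dx\le C$. Hence $\int_D\rho^q\,dx\le C$, with $C$ independent of $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Take $q$ close to $p$, with $q>p$ if $p>2$ and $q<p$ if $p<2$. Take $\beta$ slightly larger than $\beta(q)$, and define $\nu$ by
\[
\frac1\nu=1+\frac\beta{q-p}.
\]
As $\beta\to\beta(q)$ and then $q\to p$, we have $\beta/(q-p)\to(p-2)/p^2$. Therefore
\begin{equation}\label{limit}
\nu\to\frac{p^2}{(p+2)(p-1)},\qquad2-p+(p-1)\nu\to\frac4{p+2}.
\end{equation}
In particular we may assume that $\nu>0$.

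Let $T=\{x\in\Om:u^\beta P^{q-p}\ge1\}$. On $T$ we have $P^{p-1}/d\le P^p/u\le u^{\beta-1}P^q$. By Proposition \ref{moments},
\begin{equation}\label{finite}
\int_T\frac{P^{p-1}}d\,dx<\infty,\qquad\int_\Om u^{\ep-1}P^p\,dx<\infty\quad\text{for all }\ep>0 .
\end{equation}
Let $K\subset\partial\Om$ be compact. Let $\varphi_j\ge0$ be Lipschitz functions that equal $1$ on $K$, whose supports shrink to $K$, and that satisfy $|\nabla\varphi_j|\le2/d$ in $\Om$. By \eqref{mu} and the first bound in \eqref{finite},
\begin{equation}\label{test}
\mu(K)\le\liminf_{j\to\infty}\int_{\Om\setminus T}P^{p-1}|\nabla\varphi_j|\,dx .
\end{equation}

\emph{The case $p>2$.} In $\Om\setminus T$ we have $u/d\le P<u^{1-1/\nu}$, that is, $u<d^\nu$. Let $\ep\in(0,1)$, and suppose that $K$ has Hausdorff dimension less than
\[
\alpha=2-p+(p-1)(1-\ep)\nu .
\]
Cover $K$ by finitely many balls $B_{r_i}(y_i)$, $y_i\in K$, with $\sum r_i^\alpha$ as small as we wish. Let
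\[
\varphi=\max_i\,\min\big\{1,(2-|x-y_i|/r_i)_+\big\}.
\]
Then $|\nabla\varphi|\le2/d$ in $\Om$. By H\"older's inequality and \eqref{finite},
\[
\int_{\Om\setminus T}P^{p-1}|\nabla\varphi|\,dx\le C\Big(\int_{\Om\setminus T}u^{(1-\ep)(p-1)}|\nabla\varphi|^pdx\Big)^{1/p}\le C\Big(\sum_ir_i^\alpha\Big)^{1/p}.
\]
Thus $\mu(K)=0$ by \eqref{test}. The assertion follows from \eqref{limit} and the inner regularity of $\mu$.

\emph{The case $1<p<2$.} Now $P>u^{1-1/\nu}$ in $\Om\setminus T$. Fix $\nu_1>\nu$ and $r_0>0$, and consider the compact set
\[
K=\Big\{y\in\partial\Om:\sup_{B_r(y)}u\le r^{\nu_1}\text{ for all }r\le r_0\Big\}.
\]
For $r\le r_0$ let $\varphi=(1-\dist(\cdot,K)/r)_+$. At points of $\Om$ where $\varphi>0$, we have $|\nabla\varphi|\le1/r\le\min\{1/d,u^{-1/\nu_1}\}$. Hence
\[
\int_{\Om\setminus T}P^{p-1}|\nabla\varphi|\,dx\le\int_{\Om\cap\{d<r\}}u^{\frac1\nu-\frac1{\nu_1}-1}P^p\,dx .
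\]
By \eqref{finite}, this tends to zero with $r$. So $\mu(K)=0$ by \eqref{test}.

Since $r_0$ is arbitrary, $\mu$ is carried by the set $Y$ of points $y\in\partial\Om$ such that $\sup_{B_r(y)}u>r^{\nu_1}$ for some arbitrarily small $r$. Take such $y$ and $r$, and let $k=(p-1+\ep)/p$ with $\ep\in(0,1)$. The local boundedness of subsolutions and Lemma \ref{poincare}(a) give
\[
r^{k\nu_1}\le C\fint_{B_{2r}(y)}u^k\,dx\le Cr\Big(\fint_{B_{2r}(y)}|\nabla u^k|^p\,dx\Big)^{1/p}.
\]
With $\alpha=2-p+(p-1+\ep)\nu_1$, this implies
\[
r^\alpha\le C\int_{\Om\cap B_{2r}(y)}u^{\ep-1}P^p\,dx .
\]
By \eqref{finite} and the Vitali covering lemma, $Y$ has finite $\alpha$-dimensional Hausdorff measure. In view of \eqref{limit}, $\alpha$ can be taken arbitrarily close to $4/(p+2)$. A countable intersection of such sets $Y$ has the required properties.
\end{proof}

\appendix
\section{Proof of Theorem \ref{sharp}}

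We use the homogeneous $p$-harmonic function of the slit plane (see \cite{Aro}), written in a form that can be checked directly.

\begin{proof}
Identify $\RR^2$ with $\mathbb C$. Since $|1-2/p|<1$, the formula
\[
x=\tau\big(e^{2i\vartheta}+1-2/p\big),\qquad\tau>0,\quad|\vartheta|<\pi/2,
\]
defines smooth coordinates on $\mathbb C\setminus(-\infty,0]$, and $\tau$ is comparable to $|x|$. Set
\[
h=\tau^{1-1/p}\cos\vartheta,\qquad h^*=\tau^{1/p}\sin\vartheta .
\]
Taking scalar products with $\partial x/\partial\tau$ and $\partial x/\partial\vartheta$, one verifies that
\[
\nabla h=\tfrac12\,\tau^{-1/p}e^{i\vartheta},\qquad\nabla h^*=\tfrac i2\,\tau^{1/p-1}e^{i\vartheta}.
\]
Thus $|\nabla h|^{p-2}\nabla h=2^{2-p}\nabla^\perp h^*$, where $\nabla^\perp=(\partial_2,-\partial_1)$. Also, $h$ vanishes continuously on the slit.

Let $\Om=B_1(0)\setminus(-1,0]$, and let $\eta\in C_c^\infty(B_1(0))$ be equal to $1$ near the origin. Then $u=\eta h$ belongs to $W^{1,p}_0(\Om)$. Define $\bff$ in $\Om$ by
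\[
|\bff|^{p-2}\bff=|\nabla u|^{p-2}\nabla u-2^{2-p}\nabla^\perp(\eta h^*).
\]
The last term is divergence free in $\Om$, so $u$ solves \eqref{pde}. The field $\bff$ vanishes near the origin and is bounded. On the other hand, $|\nabla u|$ is comparable to $|x|^{-1/p}$ near the origin, so $\nabla u\notin L^{2p}(\Om)$.

For $p\le q<2p$, the weight $w=|x|^{q/p-2}$ belongs to $A_1$, and to $RH_\sigma$ whenever $\sigma<2p/(2p-q)$. For this weight the right-hand side of \eqref{goal} is finite and the left-hand side is infinite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP1} K. Adimurthi and N. C. Phuc, \emph{An end-point global gradient weighted estimate for quasilinear equations in non-smooth domains}, arXiv:1412.7057.

\bibitem{AP2} K. Adimurthi and N. C. Phuc, \emph{Global Lorentz and Lorentz-Morrey estimates below the natural exponent for quasilinear equations}, arXiv:1412.4833.

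\bibitem{Aro} G. Aronsson, \emph{Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$}, Manuscripta Math. 56 (1986), 135--158.

\bibitem{AM} P. Auscher and J. M. Martell, \emph{Weighted norm inequalities, off-diagonal estimates and elliptic operators. Part I}, Adv. Math. 212 (2007), 225--276.

\bibitem{BL} B. Bennewitz and J. L. Lewis, \emph{On the dimension of $p$-harmonic measure}, Ann. Acad. Sci. Fenn. Math. 30 (2005), 459--505.

\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause and S. Smirnov, \emph{Brennan's conjecture and the universal integral means spectrum}, arXiv:2610.23853.

\bibitem{Bre} J. E. Brennan, \emph{The integrability of the derivative in conformal mapping}, J. London Math. Soc. (2) 18 (1978), 261--272.

\bibitem{BWZ} S.-S. Byun, L. Wang and S. Zhou, \emph{Nonlinear elliptic equations with BMO coefficients in Reifenberg domains}, J. Funct. Anal. 250 (2007), 167--196.

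\bibitem{CP} L. A. Caffarelli and I. Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998), 1--21.

\bibitem{CT} M. Colombo and R. Tione, \emph{Non-classical solutions of the $p$-Laplace equation}, arXiv:2201.07484.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{I} T. Iwaniec, \emph{Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators}, Studia Math. 75 (1983), 293--312.

\bibitem{JK} D. Jerison and C. E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. 130 (1995), 161--219.

\bibitem{KK} T. Kilpel\"ainen and P. Koskela, \emph{Global integrability of the gradients of solutions to partial differential equations}, Nonlinear Anal. 23 (1994), 899--909.

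\bibitem{Lew} J. L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations 18 (1993), 1515--1537.

\bibitem{LNP} J. L. Lewis, K. Nystr\"om and P. Poggi-Corradini, \emph{$p$ harmonic measure in simply connected domains}, Ann. Inst. Fourier 61 (2011), 689--715.

\bibitem{Lie} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988), 1203--1219.

\bibitem{Mak} N. G. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. (3) 51 (1985), 369--384.

\bibitem{Man} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988), 473--479.

\bibitem{MP} T. Mengesha and N. C. Phuc, \emph{Global estimates for quasilinear elliptic equations on Reifenberg flat domains}, Arch. Ration. Mech. Anal. 203 (2012), 189--216.

\bibitem{OA1} OpenAI, \emph{Brennan's conjecture and sharp inverse-square integral means}, preprint, 2026, github.com/openai/math.

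\bibitem{OA2} OpenAI, \emph{A strict inverse-first-power bound for univalent functions}, preprint, 2026, github.com/openai/math.

\bibitem{Sav} G. Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. 152 (1998), 176--201.

\bibitem{Sch} A. Schikorra, \emph{Failure of $L^r$-Calder\'on-Zygmund estimates for the $p$-Laplace equation for small $r$}, arXiv:2408.03546.

\bibitem{Shen} Z. Shen, \emph{Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators}, Ann. Inst. Fourier 55 (2005), 173--197.

\bibitem{Tol} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\end{thebibliography}

\end{document}
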